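\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\arr}{\longrightarrow}
\newcommand{\M}{\mathcal{M}}
\newcommand{\alb}{\mathsf{X}}
\newcommand{\nuke}{\mathcal{N}}
\newcommand{\G}{\Gamma}
\newcommand{\lims}{\mathcal{J}_G}
\newcommand{\til}{\mathcal{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathsf{D}}
\DeclareMathOperator{\img}{IMG}
\DeclareMathOperator{\cdim}{c.dim}
\DeclareMathOperator{\ldim}{l.dim}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Conformal dimension of limit spaces]{Conformal dimension of limit spaces: Frostman pairs and Thurston obstructions}
\author{Claude}
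\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ahlfors-regular conformal dimension $Q$ of the limit space of a contracting self-similar group is known to be the exponent above which the moduli of the Schreier graphs decay exponentially. We show that, when $Q>1$, it is also the largest exponent for which the limit space carries a random continuum satisfying a Frostman-type estimate. Consequently, every quasisymmetric image of the limit space has positive $Q$-dimensional Hausdorff measure, and the moduli tend to infinity below $Q$. For iterated monodromy groups of obstructed Thurston maps without Levy cycles, we compute the asymptotic $p$-moduli for $2\le p\le Q$ and show that $Q$ is the critical exponent of the obstructions. This proves a conjecture from Bonk's 2006 ICM address.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

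Conformal dimension, which goes back to P.~Pansu~\cite{Pan}, measures how far the Hausdorff dimension of a space can be lowered by a quasisymmetric change of the metric. Limit spaces $\lims$ of contracting self-similar groups $G$ come with a canonical quasisymmetry class, that of their visual metrics. They include the Julia sets of post-critically finite rational functions and the spheres of expanding Thurston maps without periodic critical points. We write $\cdim(G)$ for the infimum of the dimensions of the \emph{Ahlfors-regular} metrics in this class.

Let $G$ be an infinite finitely generated contracting group acting on the words over an alphabet $\alb$, and let $M_p(n)$ be the $p$-modulus of the family of essential paths in its $n$th Schreier graph (see Section~\ref{s:groups}). The \emph{asymptotic modulus} and the \emph{contraction coefficient} are
\[
\theta_p=\lim_{n\to\infty}M_p(n)^{\frac1{np}},\qquad
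\eta_p=\lim_{n\to\infty}\Bigl(\limsup_{l(g)\to\infty}\frac{\sum_{v\in\alb^n}l(g|_v)^p}{l(g)^p}\Bigr)^{\frac1{np}},
\]
where $l$ is the word length. Both are non-increasing in $p$. Put $\ldim(G)=\inf\{p\colon\eta_p<1\}$. Our starting point is the following theorem of V.~Nekrashevych, which builds on work of M.~Carrasco Piaggio~\cite{Ca1}.

\begin{theorem}[{\cite[Theorem~1.3 and Sections~4.2, 4.3, 5.1]{N1}}]
\label{th:known}
The function $\theta_p$ is continuous on $(1,\infty)$. For $p>1$ we have $\eta_p\le\theta_p$, and $\theta_p<1$ holds if and only if $p>\cdim(G)$.
\end{theorem}

This theorem concerns only Ahlfors-regular metrics. It does not say whether the moduli grow below the critical exponent, and it describes that exponent only through a limit. Our first result deals with the first two points for all contracting groups. It rests on the following variant of the hypothesis in Pansu's lower bound for conformal dimension (see~\cite{Pan} and~\cite[Section~4.1]{MT}).

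\begin{defi}
Let $p>1$. A \emph{Frostman $p$-pair} on a compact metric space $Z$ consists of a Borel probability measure $\PP$ on the set of continua $K\subset Z$ of diameter at least some $c>0$, and a Borel probability measure $\mu$ on $Z$, such that for some $A,C\ge1$
\begin{equation}
\label{eq:pair}
\PP\{K\colon K\cap B(\xi,r)\ne\emptyset\}\le C\mu(B(\xi,Ar))^{1-1/p}
\end{equation}
for all open balls $B(\xi,r)$.
\end{defi}

\begin{theorem}
\label{th:A}
Let $G$ be an infinite finitely generated contracting group, and let $Q=\cdim(G)$.
\begin{enumerate}
\item For $p>1$, the space $\lims$ carries a Frostman $p$-pair if and only if $p\le Q$.
\item For every metric on $\lims$ quasisymmetric to a visual metric, Ahlfors-regular or not, the $Q$-dimensional Hausdorff measure of $\lims$ is positive.
\item If $1\le p<Q$, then $M_p(n)\ge c\,n^{1-p/Q}$ for some $c>0$ and all $n$.
\end{enumerate}
\end{theorem}

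Thus a criterion of Pansu's type always detects the exact value of $Q$, whether or not the conformal dimension is attained. By (2), dropping Ahlfors regularity from the definition does not change $\cdim(G)$. This equality of dimensions was proved by S.~Eriksson-Bique~\cite{EB} for connected and locally connected quasiself-similar spaces. He also bounded the Hausdorff measure from below under the combinatorial Loewner property. Statement (2) gives the critical measure with none of these connectivity or Loewner assumptions. By (3), the bound $\cdim(G)\le p$ follows as soon as $M_p(n)$ is bounded along a subsequence.

Our second result gives the value of $Q$ for a large class of groups. A \emph{Thurston map} is an orientation-preserving branched covering $f\colon S^2\arr S^2$ of degree at least $2$ whose post-critical set $P$ is finite. A \emph{multicurve} $\Cc$ is a non-empty family of disjoint, pairwise non-isotopic simple closed curves in $S^2\setminus P$ that are \emph{non-peripheral}, i.e., have at least two points of $P$ on each side. Its \emph{Thurston $p$-matrix} is
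\[
T_p(\gamma,\gamma')=\sum_\delta\deg(f\colon\delta\to\gamma')^{1-p},\qquad\gamma,\gamma'\in\Cc,
\]
where $\delta$ runs over the components of $f^{-1}(\gamma')$ isotopic to $\gamma$. Let $\lambda_p(\Cc)$ be its spectral radius, and put $\lambda_p(f)=\max_\Cc\lambda_p(\Cc)$; only finitely many matrices occur. We call $f$ \emph{obstructed} if $\lambda_2(f)\ge1$.

A \emph{Levy cycle} is a cyclically ordered multicurve in which each curve is isotopic to a degree one preimage of the next. If $f$ is obstructed and has no Levy cycles, then $\lambda_p(f)$ strictly decreases to $0$ (see~\cite[Appendix~A]{HP1}). So there is a unique $Q(f)\ge2$ with $\lambda_{Q(f)}(f)=1$.

\begin{theorem}
\label{th:B}
Let $f$ be an obstructed Thurston map without Levy cycles, and let $G=\img(f)$ be its iterated monodromy group. Then $G$ is contracting,
\[
\cdim(G)=\ldim(G)=Q(f),
\]
and $\theta_p^p=\eta_p^p=\lambda_p(f)$ for all $p\in[2,Q(f)]$.
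\end{theorem}

\begin{corollary}
\label{cor:bonk}
Let $f$ be an obstructed expanding Thurston map without periodic critical points, in the sense of~\cite{BM}. Then the Ahlfors-regular conformal dimension of $S^2$ with a visual metric of $f$ is equal to $Q(f)$.
\end{corollary}

The corollary proves~\cite[Conjecture~6.4]{Bo}, often called the Bonk--Geyer--Pilgrim conjecture. The lower bound was proved by P.~Ha\"{\i}ssinsky and K.~Pilgrim~\cite{HP1}. Analogous lower bounds for graph energies and for $\eta_p$ are due to I.~Park~\cite{Park} and to N.~Matte Bon, V.~Nekrashevych and T.~Zheng~\cite{MNZ}. That $G$ is contracting is a result of L.~Bartholdi and D.~Dudko~\cite{BD}. Our contribution is the matching upper bound. It also answers, for these groups and these exponents, the question from~\cite{N1} of when $\eta_p=\theta_p$.

One statement remains out of our reach. K.~Pilgrim and D.~Thurston~\cite{PT} conjecture, for virtual endomorphisms of graphs, that the critical exponent is the only one at which the asymptotic energy equals $1$. The analogue here is that $\theta_p>1$ for all $1\le p<\cdim(G)$. We obtain this for the groups of Theorem~\ref{th:B}. In general we prove only the polynomial growth in Theorem~\ref{th:A}(3).

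\subsection{Structure of the paper}

Section~\ref{s:groups} fixes notation. In Section~\ref{s:pairs} we prove Theorem~\ref{th:A}. The Frostman pair is a limit of extremal measures on paths, taken along the levels at which a weighted modulus reaches a new maximum.

Section~\ref{s:thurston} contains the proof of Theorem~\ref{th:B}. We cut the sphere along a maximal obstruction, following Pilgrim's decomposition theory~\cite{Pi,Se}, and reassemble the resulting rational maps with long flat cylinders. This gives a virtual endomorphism whose $p$-energy can be estimated pointwise. Controlling dimension by such energies is an idea of~\cite{Th,PT,N2}, and gluing expanding metrics along annuli appears in~\cite{BD}.

\section{Self-similar groups}
\label{s:groups}

\subsection{Main definitions}

We follow~\cite{N3,N1}. A \emph{self-similar group} is a group $G$ acting faithfully on the tree of finite words over $\alb$, such that $g(vw)=g(v)g|_v(w)$ for some \emph{sections} $g|_v\in G$. Put $\D=|\alb|$. The group is \emph{contracting} if some finite set contains, for every $g$, all sections $g|_v$ with $|v|$ large enough. The smallest such set is the \emph{nucleus} $\nuke$. It is symmetric, contains $1$, and is closed under taking sections.

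The limit space $\lims$ is a compact quotient of the space of left-infinite words. The \emph{tile} $\til_w$ of level $|w|$ is the image of the set of words ending in $w$. Thus $\til_{uw}\subset\til_w$. Two tiles $\til_w,\til_{w'}$ of the same level intersect if and only if $w'\in\nuke(w)$.

We fix a \emph{visual metric} $d_0\asymp e^{-\alpha\ell}$, where $\ell(\xi,\zeta)$ is the largest level on which $\xi$ and $\zeta$ lie in intersecting tiles. Tiles of level $k$ have diameter $O(e^{-\alpha k})$. The number of them that meet a ball of radius $Ae^{-\alpha k}$ is bounded in terms of $A$. In particular, $d_0$ is doubling.

The letters $c,C$ denote positive constants that may change from line to line, and $p'=p/(p-1)$.

\subsection{Essential paths}

A \emph{path} $\gamma$ in the Schreier graph $\G_n$ is given by $v_0\in\alb^n$ and $s_1,\ldots,s_m\in\nuke$. Its vertices are $v_i=s_i\cdots s_1(v_0)$, and its \emph{label} is $(s_m\cdots s_1)|_{v_0}$. It is \emph{essential} if the label is not in $\nuke$. A function $\phi\colon\alb^n\arr[0,\infty)$ is \emph{admissible} if $\phi(\gamma):=\sum_i\phi(v_i)\ge1$ for every essential path, and
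\[
M_p(n)=\min\Bigl\{\sum_{v\in\alb^n}\phi(v)^p\colon\phi\text{ is admissible}\Bigr\}.
\]
Using weights on edges changes $M_p(n)$ by a bounded factor~\cite[Section~4.1]{N1}. We write $|\gamma|=\bigcup_i\til_{v_i}$.

Let $h_i$ be the label of the initial segment ending in $v_i$. An essential path is \emph{reduced} if $h_i\in\nuke$ for $i<m$ and the pairs $(v_i,h_i)$ are distinct. Every essential path can be made reduced by truncating it and deleting segments. Hence admissibility can be tested on the finite set of reduced paths.

Write $v_i=u_iw_i$ with $|w_i|=k$. The $u_i$ form the \emph{prefix path} in $\G_{n-k}$, and the $w_i$ form the \emph{suffix path} in $\G_k$. The suffix path has the same label as $\gamma$. The label of the prefix path from $u_0$ to $u_i$ maps $w_0$ to $w_i$.

\begin{lemma}
\label{lem:paths}
Let $G$ be infinite, finitely generated and contracting. Then every $\G_n$ contains an essential path. There is $c_0>0$ such that $\diam|\gamma|\ge c_0$ for all essential paths of sufficiently large level.
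\end{lemma}

\begin{proof}
Choose $m$ so that the sections of the generators on level $m$ lie in $\nuke$. If $\G_n$ had no essential path, all sections of all elements on level $m+n$ would lie in $\nuke$, and $G$ would be finite.

Let $b$ bound, for all $k$, the number of tiles of level $k$ met by a set of diameter at most $e^{-\alpha k}$. Choose $k$ so that all level $k$ sections of elements of $\nuke^{b|\nuke|}$ lie in $\nuke$. A reduced path with at most $b$ distinct vertices has at most $b|\nuke|$ edges. So every essential path in $\G_k$ has more than $b$ distinct vertices. Applying this to the suffix path of $\gamma$ gives $\diam|\gamma|>e^{-\alpha k}$.
\end{proof}

The sets $|\gamma|$ are chains of tiles. Hence any Hausdorff limit of such sets, for essential paths of levels tending to infinity, is a continuum of diameter at least $c_0$. In particular, $\cdim(G)\ge1$.

\section{Frostman pairs}
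\label{s:pairs}

In this section $G$ is as in Theorem~\ref{th:A}.

\subsection{Existence}

Let $p>1$. For a probability measure on the reduced essential paths of $\G_n$, let $\Phi(v)$ be the expected number of visits to $v$. The minimax theorem gives the standard duality (compare~\cite{ADS})
\begin{equation}
\label{eq:duality}
M_p(n)^{-1/p}=\max_{\phi\ge0,\ \|\phi\|_p\le1}\ \min_\gamma\phi(\gamma)=\min\|\Phi\|_{p'}.
\end{equation}
Let $\PP_n$ be a minimizing measure and $\Phi_n$ its visit function. Define a probability measure on $\alb^n$ by $\mu_n(v)=\Phi_n(v)^{p'}/\|\Phi_n\|_{p'}^{p'}$. Choose $k_0$ so that the sections of elements of $\nuke^2$ on levels $\ge k_0$ lie in $\nuke$.

\begin{lemma}
\label{lem:local}
For $k_0\le k\le n$ and $w\in\alb^k$ we have
\[
\PP_n\{|\gamma|\cap\til_w\ne\emptyset\}\le|\nuke|^{3/p}\Bigl(\frac{M_p(n-k)}{M_p(n)}\Bigr)^{1/p}\mu_n(V_w)^{1/p'},
\]
where $V_w$ is the set of words of length $n$ with a suffix in $\nuke^3(w)$.
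\end{lemma}

\begin{proof}
Let $\phi$ realize $M_p(n-k)$. For $|w'|=k$ put $\psi(uw')=\phi(u)$ if $w'\in\nuke^3(w)$, and $\psi(uw')=0$ otherwise.

Suppose that $|\gamma|$ meets $\til_w$. Then $\gamma$ has a vertex $uw'$ with $w'\in\nuke(w)$. Consider the two halves of $\gamma$, both oriented away from this vertex, and let $h_+,h_-$ be the labels of their prefix paths. The label of $\gamma$ is a level $k$ section of $h_+h_-^{-1}$, so $h_+$ and $h_-$ cannot both lie in $\nuke$.

Follow a half with $h_\pm\notin\nuke$ until its prefix path first becomes essential. Up to and including that moment, the labels of the prefix path lie in $\nuke^2$, so the suffixes lie in $\nuke^3(w)$. Hence $\psi(\gamma)\ge1$. The probability in question is therefore at most
\[
\sum_{v\in V_w}\psi(v)\Phi_n(v)\le\|\psi\|_p\,\|\Phi_n\|_{p'}\,\mu_n(V_w)^{1/p'}.
\]
It remains to use $\|\psi\|_p^p\le|\nuke|^3M_p(n-k)$ and~\eqref{eq:duality}.
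\end{proof}

\begin{proposition}
\label{pr:exist}
If $p>1$ and $\theta_p\ge1$, then $(\lims,d_0)$ carries a Frostman $p$-pair.
\end{proposition}

\begin{proof}
For $j\ge2$ put $t_j=1-1/j$. Since $\theta_p\ge1$, the sequence $M_p(n)t_j^{-n}$ tends to infinity with $n$. So there is $n_j\ge j$ at which it is at least as large as all its previous terms, that is,
\[
M_p(n_j-k)\le t_j^{-k}M_p(n_j)\qquad\text{for }0\le k\le n_j.
\]
Regard $\PP_{n_j}$ as a measure on the compact space of non-empty closed subsets of $\lims$, via $\gamma\mapsto|\gamma|$. Regard $\mu_{n_j}$ as a measure on $\lims$ by choosing a point in each tile. Along a subsequence they converge weakly to probability measures $\PP$ and $\mu$. By the remark after Lemma~\ref{lem:paths}, $\PP$ is supported on continua of diameter at least $c_0$.

Let $e^{-\alpha k}\le r<e^{-\alpha(k-1)}$ with $k\ge k_0$. The ball $B(\xi,r)$ meets boundedly many tiles $\til_w$ of level $k$. For each of them, the tiles $\til_{w'}$ with $w'\in\nuke^3(w)$ lie in the closed ball $\overline B(\xi,Ar)$, where $A$ is a constant. For $n_j\ge k$, Lemma~\ref{lem:local} gives
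\[
\PP_{n_j}\{K\cap B(\xi,r)\ne\emptyset\}\le Ct_j^{-k/p}\mu_{n_j}(\overline B(\xi,Ar))^{1/p'}.
\]
The event on the left is open and the ball on the right is closed. So the inequality passes to the limit, and $t_j^{-k/p}\to1$. After increasing $A$ we get~\eqref{eq:pair} for these radii. For larger radii we may assume that $B(\xi,Ar)=\lims$, and then~\eqref{eq:pair} is trivial.
\end{proof}

\subsection{Hausdorff measure}

The measure $\mu$ need not be doubling, so we supplement Pansu's argument with a stopping time.

\begin{proposition}
\label{pr:hausdorff}
A Frostman $p$-pair on a compact metric space $(Z,d)$ is also a Frostman $p$-pair for every metric quasisymmetric to $d$. If such a pair exists, then $\mathcal H^p(Z)>0$.
\end{proposition}

\begin{proof}
Let the identity map $(Z,d)\arr(Z,d')$ be $\omega$-quasisymmetric. The $d'$-diameters of the continua are bounded below by compactness. Let $B=B_{d'}(\xi,r)$ and $s=\sup_{\zeta\in B}d(\xi,\zeta)$. If $s=0$, then $\xi$ is isolated and no non-degenerate continuum meets $B$. Otherwise $B\subset B_d(\xi,2s)$. Comparing with a point $\zeta\in B$ such that $d(\xi,\zeta)>s/2$, we get $B_d(\xi,2As)\subset B_{d'}(\xi,\omega(4A)r)$. This proves the first statement.

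The diameter of a continuum covered by open balls is at most the sum of the diameters of those balls that meet it. Taking expectations, we see that every countable cover of $Z$ by balls $B(\xi_i,r_i)$ satisfies
\begin{equation}
\label{eq:cover}
\sum_ir_i\,\mu(B(\xi_i,Ar_i))^{1/p'}\ge c_1,
\end{equation}
where $c_1>0$ does not depend on the cover.

Fix a large $L$, and let $E$ be the set of points $\xi$ such that $\mu(B(\xi,r))>Lr^p$ for some $r>0$. Such radii are bounded. For $\xi\in E$ choose one of them, $r_\xi$, larger than half of their supremum. Then $\mu(B(\xi,5Ar_\xi))\le L(5Ar_\xi)^p$. By the $5r$-covering lemma there are disjoint balls $B(\xi_i,r_{\xi_i})$ whose fivefold enlargements cover $E$. Disjointness gives $\sum r_{\xi_i}^p\le1/L$. Since $1+p/p'=p$, the enlarged balls contribute to~\eqref{eq:cover} at most
\[
CL^{1/p'}\sum_ir_{\xi_i}^p\le CL^{-1/p}.
\]
Choose $L$ so that this is less than $c_1/2$. A ball of radius $r$ centered in $Z\setminus E$ contributes at most $CL^{1/p'}r^p$. If $\mathcal H^p(Z)=0$, then $Z\setminus E$ is covered by such balls with total contribution less than $c_1/2$. This contradicts~\eqref{eq:cover}.
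\end{proof}

\subsection{Growth of the moduli}

\begin{proof}[Proof of Theorem~\ref{th:A}]
If $1<p\le Q$, then $\theta_p\ge1$ by Theorem~\ref{th:known}, and Proposition~\ref{pr:exist} provides a $p$-pair. Conversely, by Proposition~\ref{pr:hausdorff}, a $p$-pair forces every metric in the quasisymmetry class to have dimension at least $p$. This proves (1), and also (2) for $Q>1$. For $Q=1$, statement (2) holds because $\lims$ contains a non-degenerate continuum.

To prove (3), take a $Q$-pair for $d_0$, with continua of diameter at least $c_0$. For $w\in\alb^n$ put $\Psi_n(w)=\PP\{K\cap\til_w\ne\emptyset\}$. Enclose each tile of level $n$ in a ball of radius $Ce^{-\alpha n}$. The $A$-fold enlargements of these balls have bounded overlap, so~\eqref{eq:pair} gives $\|\Psi_n\|_{Q'}\le C$.

Let $\xi\in\til_w$ and $\diam\til_w<r<c_0/2$. Each of our continua that meets $\til_w$ also meets the sphere of radius $r$ around $\xi$. This sphere is covered by boundedly many balls of radius $r/(2A)$ centered on it. Hence
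\[
\Psi_n(w)^{Q'}\le C\mu\{\zeta\colon r/2<d_0(\xi,\zeta)<3r/2\}.
\]
For $r=4^{-i}$ these annuli are disjoint, and for large $n$ at least $cn$ values of $i$ are allowed. Therefore
\begin{equation}
\label{eq:noatoms}
\|\Psi_n\|_\infty\le Cn^{-1/Q'}.
\end{equation}
Interpolating between the two bounds, we get $\|\Psi_n\|_{p'}\le Cn^{1/Q-1/p}$ for $1\le p<Q$.

Choose $k$ so that points at distance at least $c_0$ never lie in intersecting tiles of level $k$. The words of length $n+k$ whose tiles meet $K$ span a connected subgraph of $\G_{n+k}$. It contains a path without repeated vertices from some $uw$ to some $u'w'$, where $|w|=|w'|=k$ and $w'\notin\nuke(w)$. The label of its prefix path maps $w$ to $w'$, so the prefix path is essential. Taking expectations, we obtain for every admissible $\phi$ on $\alb^n$
\[
1\le\sum_{u\in\alb^n,\ w\in\alb^k}\phi(u)\Psi_{n+k}(uw)\le\D^{k/p}\|\phi\|_p\|\Psi_{n+k}\|_{p'}.
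\]
Thus $M_p(n)\ge cn^{1-p/Q}$.
\end{proof}

We record a purely topological criterion for dimension one. It may be compared with the metric criterion of~\cite{Ca2} and with the theorem on crochet maps in~\cite{Park}.

\begin{corollary}
If some countable subset of $\lims$ meets every non-degenerate continuum, then $\cdim(G)=1$.
\end{corollary}

\begin{proof}
If $Q>1$, then by~\eqref{eq:noatoms} the random continuum almost surely misses any given point, hence any given countable set.
\end{proof}

\section{Obstructed Thurston maps}
\label{s:thurston}

Let $f$ be as in Theorem~\ref{th:B}. Put $\D=\deg f$, $\M=S^2\setminus P$ and $\M_1=f^{-1}(\M)$.

We recall how $G=\img(f)$ is computed; see~\cite{N3} or~\cite[Section~2.1]{N1}. Take any map $\iota\colon\M_1\arr\M$ homotopic to the inclusion and a basepoint $o\in\M$. Put $\alb=f^{-1}(o)$, and choose paths $\ell_x$ from $o$ to $\iota(x)$. If a loop $g$ has a lift $\tilde g$ from $x$ to $x'$, then
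\begin{equation}
\label{eq:section}
g(x)=x',\qquad g|_x=[\ell_{x'}^{-1}\,\iota(\tilde g)\,\ell_x],
\end{equation}
where paths are traversed from right to left. The group $G$ is the faithful quotient of the resulting action of $\pi_1(\M,o)$. The numbers $\theta_p$ and $\eta_p$ do not depend on these choices.

\subsection{The lower bound}

The following is a version of~\cite[Theorem~4.10]{MNZ}. We include the short proof.

\begin{lemma}
\label{lem:lower}
We have $\lambda_p(f)\le\eta_p^p$ for all $p>1$.
\end{lemma}

\begin{proof}
It suffices to consider a multicurve whose matrix is irreducible and non-zero. Let $g_\gamma\in G$ represent its curves. A degree $d$ component of $f^{-n}(\gamma')$ isotopic to $\gamma$ gives a cycle of length $d$ of $g_{\gamma'}$ on $\alb^n$. At the words of this cycle, the sections of $g_{\gamma'}^d$ are conjugate to $g_\gamma^{\pm1}$.

For $\gamma'=\gamma$ such a component exists for some $n$, and $d\ge2$ because there are no Levy cycles. If $g_\gamma$ had finite order $k$, we would get $d\mid k$ and $g_\gamma^{k/d}=1$. So all $g_\gamma$ have infinite order.

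Now fix $n$, and let $m\to\infty$ through multiples of $(\D^n)!$. At each of the $d$ words $v$ of a cycle as above,
\[
l(g_{\gamma'}^m|_v)\ge l(g_\gamma^{m/d})-O(1)\ge l(g_\gamma^m)/d-O(1).
\]
Let $a_n$ be the upper limit in the definition of $\eta_p$. Then the positive row vector $y_\gamma=l(g_\gamma^m)^p$ satisfies $yT_p^n\le(a_n+o(1))y$. So the spectral radius of $T_p$ is at most $a_n^{1/n}$, which tends to $\eta_p^p$.
\end{proof}

\subsection{Decomposition}
\label{ss:decomposition}

Consider the multicurves that admit a strictly positive vector $r$ with
\begin{equation}
\label{eq:r}
T_2r\ge r.
\end{equation}
Every multicurve with $\lambda_2\ge1$ contains one of them, namely the support of a non-negative leading eigenvector. Fix such a multicurve $\Cc$ with the largest possible number of curves. It has two properties.

First, the isotopy classes of the non-peripheral components of $f^{-1}(\Cc)$ are exactly the classes of $\Cc$. Indeed, they form a multicurve, which contains $\Cc$ by~\eqref{eq:r}. Extending $r$ by small positive numbers preserves~\eqref{eq:r}, so maximality applies.

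Second, $\lambda_2(\Delta)<1$ for every multicurve $\Delta$ whose curves are disjoint from, and not isotopic to, those of $\Cc$. Otherwise a part of $\Delta$ could be added to $\Cc$.

Let $P_\infty\subset P$ be the union of the periodic cycles containing a critical point. Let $\Cc^+$ consist of $\Cc$ and a small loop $\gamma_a$ around each $a\in P_\infty$. Call a curve \emph{trivial} if it bounds a disc containing at most one point of $P$ and no point of $P_\infty$. Every non-trivial component of $f^{-1}(\Cc^+)$ is isotopic to a curve of $\Cc^+$, and all curves of $\Cc^+$ occur in this way.

Define the matrix $T_p^+$ for $\Cc^+$ by the same formula as $T_p$. It is block triangular. One diagonal block is $T_p$. The other corresponds to the cycles of $P_\infty$ and has spectral radius less than $1$ for $p>1$.

Thicken the curves $\gamma\in\Cc$ to disjoint closed annuli $A_\gamma$, and let $A_{\gamma_a}$ be a small closed punctured disc around $a$. Let $Y$ be the compact surface obtained by removing from $S^2$ their interiors and the points of $P_\infty$. Put $Y'=f^{-1}(Y)$. The components $A_\delta$ of the preimages of the sets $A_\gamma$ are indexed by the components $\delta$ of $f^{-1}(\Cc^+)$. Let $d_\delta$ be the degree of $f$ on $A_\delta$.

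For $\gamma\in\Cc^+$, the sets $A_\delta$ with $\delta$ isotopic to $\gamma$ are parallel. Together with the annuli between them, they form an annulus or a punctured disc $B_\gamma$ disjoint from $P$. Each annulus between two consecutive sets $A_\delta$ is the union of one component of $Y'$ and of discs with trivial boundaries. The rest of the sphere is isotopic to $Y$ relative to $P$. Each of its components is again the union of discs with trivial boundaries and one component of $Y'$, which we call \emph{principal}.

Cap every boundary circle of $Y$ by a disc, and call the center of the disc a \emph{node}. We get a finite union of spheres $\Sigma$, \emph{marked} by the nodes and by $P\cap Y$. Each sphere has at least three marked points, including at least one node.

Cap the principal components in the same way to get $\Sigma'$, and extend $f$ by coning to a branched covering $\Sigma'\arr\Sigma$. The isotopy above identifies $\Sigma'$ with $\Sigma$. Here, if a cap replaces a disc with trivial boundary containing a point of $P$, its center is identified with that point. This is the standard decomposition of~\cite{Pi}. It yields a branched self-covering $F$ of $\Sigma$ that sends nodes to nodes and marked points to marked points, and whose critical values are marked.

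Every cycle of nodes contains a critical point of $F$. Otherwise it would give a Levy cycle in $\Cc$ or a non-critical cycle in $P_\infty$. The other cycles of marked points are cycles of $f$ in $P\setminus P_\infty$, so they contain no critical points.

\begin{lemma}
\label{lem:rational}
There is a complex structure on $\Sigma$ with the following property. If $\Sigma'$ is given the pulled-back structure, then the identification $\Sigma'\arr\Sigma$ is isotopic, relative to the marked points, to a conformal isomorphism $j$.
\end{lemma}

\begin{proof}
We use Thurston's theorem~\cite{DH} in its marked form~\cite[Theorem~2.1]{BCT}. Consider a Thurston map whose orbifold is not of type $(2,2,2,2)$, with a finite forward invariant marked set containing its post-critical set. If $\lambda_2<1$ for all multicurves in the complement of the marked set, then the marked map is combinatorially equivalent to a rational function.

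Let $S_0\to S_1\to\cdots\to S_k=S_0$ be a cycle of spheres of $F$. The return map $F^k|_{S_0}$ has a periodic node, hence a periodic critical point. So it has degree at least $2$ and is not of type $(2,2,2,2)$.

Suppose that it has a multicurve $\Delta_0=\Delta_k$ with $\lambda_2\ge1$. For $i=k-1,\ldots,1$, let $\Delta_i$ consist of the non-peripheral classes of components of $F^{-1}(\Delta_{i+1})$ in $S_i$. The union $\Delta$ of the $\Delta_i$ can be drawn in $Y$. There it is a multicurve for $f$, with no curve isotopic to a curve of $\Cc$. Preimages of peripheral curves are peripheral, so the $k$th power of the matrix of $\Delta$ dominates the matrix of $\Delta_0$. Hence $\lambda_2(\Delta)\ge1$, contrary to the second property of $\Cc$.

Thus $S_0$ has a complex structure that is invariant up to isotopy under $F^k$. Pull it back along the cycle, and then to the preperiodic spheres.
\end{proof}

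Let $R=f\circ j^{-1}$, a holomorphic self-map of $\Sigma$. By B\"ottcher's theorem, there are local coordinates $e^{-(t+i\vartheta)}$ at the nodes in which $R$ multiplies $t$ by its local degree. Choose $t_0\ge1$ so that the discs $\{t\ge t_0\}$ are disjoint and contain no marked points other than the nodes. After an isotopy, we may assume that they are the caps. Set $t=t_0$ on $Y$, and write $Y_s=\{t\le s\}$. Note that $t\circ R\ge t$.

\subsection{A weight on the small spheres}

Put $\nu=\infty$ at the nodes and $\nu=1$ at unmarked points. At any other marked point $a$, let $\nu(a)$ be three times the least common multiple of the local degrees of the iterates of $R$ at the preimages of $a$. This is finite, since all periodic critical points are nodes. Then $\nu(y)\deg_yR$ divides $\nu(R(y))$, and every component of the orbifold $(\Sigma,\nu)$ is hyperbolic.

Let $\sigma$ be the hyperbolic metric of this orbifold. It has finite area. Let $\rho$ be the conformal metric equal to $\sigma$ on $Y$ and to $|dt+i\,d\vartheta|$ in the open caps. Then $\rho\asymp t\sigma$. For functions on the set of unmarked points, define
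\[
\mathcal L_ph(x)=\sum_{R(y)=x}h(y)\|R'(y)\|_\rho^{-p}.
\]

\begin{lemma}
\label{lem:weight}
For every $p>2$ there are $\kappa_0<1$ and a Borel function $h$ such that $\mathcal L_ph\le\kappa_0h$ and $ct^{-p}\le h\le Ct^{1-p/2}$.
\end{lemma}

\begin{proof}
By the divisibility condition, inverse branches of $R$ lift to holomorphic maps between the universal covers of the orbifolds. So $R$ does not contract $\sigma$.

Let $m$ be the number of nodes. An orbit of spheres of length $m$ contains a full cycle. Its return map has degree at least $2$, so it cannot be a local isometry of an orbifold of finite area. By the Schwarz--Pick lemma and compactness, $R^m$ therefore expands $\sigma$ uniformly on $Y$. In the caps, $R^m$ multiplies $t$ by at least $2$. Hence $R$ does not contract the metric $t^{1/2}\sigma$, and $R^m$ expands it uniformly everywhere.

For $R^k(y)=x$, let $a_k(y)$ be the ratio $\sigma/(R^k)^*\rho$ at $y$. We have shown that, for some $\Lambda>1$,
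\[
a_k(y)\le C\Lambda^{-k}t(x)^{-1/2}.
\]

We claim that $\sum_{R^k(y)=x}a_k(y)^2\le C$. Take a disc $V$ of fixed radius centered at $x$, either in one of finitely many orbifold charts or in the plane of the coordinate $t+i\vartheta$. On $V$ the metric $\rho$ is comparable to the Euclidean one, and the projection $V\arr\Sigma$ has bounded multiplicity. All branches $\psi$ of $R^{-k}$ at $x$ extend to $V$ and lift to maps into the unit disc. So the squared densities of the metrics $\psi^*\sigma$ are subharmonic. Their integrals over $V$ add up to at most a constant times the $\sigma$-area of $\Sigma$. The claim follows from the mean value inequality.

For $h_0=(\sigma/\rho)^p\asymp t^{-p}$ we now get
\[
\mathcal L_p^kh_0(x)=\sum_{R^k(y)=x}a_k(y)^p\le C\Lambda^{-k(p-2)}t(x)^{1-p/2}.
\]
Take $\kappa_0\in(\Lambda^{2-p},1)$ and $h=\sum_{k\ge0}\kappa_0^{-k}\mathcal L_p^kh_0$.
\end{proof}

\subsection{Gluing}

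Let $\tau$ be a large parameter. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\tau\to\infty$, and constants do not depend on $\tau$ unless we say so.

Extend the complex structure and the metric $\rho$ from $Y$ to $\M$ by making $A_\gamma$ a flat cylinder of circumference $2\pi$ and length $\tau^2r_\gamma$. Here $r$ is the vector from~\eqref{eq:r}, and $r_{\gamma_a}=\infty$. The angular coordinate on $A_\gamma$ does not depend on $\tau$, and it agrees with $\pm\vartheta$ on the boundary up to rotations. Then $Y_\tau$ is identified with a neighborhood of $Y$ in $S^2$.

Give $\M_1$ the metric $f^*\rho$. After division by $d_\delta$, the cylinder $A_\delta$ has circumference $2\pi$ and length $\tau^2r_{f(\delta)}/d_\delta$. We call this its \emph{normalized} metric.

Let $W$ be the union of the components of $f^{-1}(Y_\tau)$ that contain the principal components. The map $j$ is defined on $W$, and $j(W)=R^{-1}(Y_\tau)\subset Y_\tau$. By Lemma~\ref{lem:rational} and isotopy extension, $j|_W$ extends to a homeomorphism $J$ of $S^2$ isotopic to the identity relative to $P$. The complement of $W$ in $S^2\setminus P_\infty$ consists of the sets $B_\gamma\setminus W$ and of discs with trivial boundaries.

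Let $b$ be a point that is not a node but is mapped by $R$ to a node. Near $b$ we use a coordinate $z$ with $t\circ R=-(\deg_bR)\log|z|$. In this coordinate $\rho\asymp|z|^{1/\nu(b)-1}|dz|$. Hence on the trivial cylinders adjacent to the principal components we have
\begin{equation}
\label{eq:decay}
\|Dj(y)\|\le Ce^{-c\,t(f(y))}.
\end{equation}
Here and below, differentials are measured from $f^*\rho$ to $\rho$.

\begin{lemma}
\label{lem:iota}
There is a continuous piecewise smooth map $\iota\colon\M_1\arr\M$, homotopic to the inclusion, with the following properties.
\begin{enumerate}
\item On $W$ we have $\iota=j$.
\item On the complementary discs of $W$ we have $\|D\iota\|=o(1)$.
\item The set $B_\gamma\setminus W$ is mapped into $A_\gamma\setminus\{t<\tau/\D\}$. On this set, $\|D\iota\|\le(1+o(1))/d_\delta$ on the non-trivial cylinders $A_\delta$, $\|D\iota\|=O(1)$ on $Y'$, and $D\iota=0$ elsewhere.
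\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a complementary disc. It corresponds to a point $b$ as above, and it contains a point $a$ of $P$ exactly when $b$ is marked. It begins with a flat cylinder. On the first unit of length of this cylinder, $j$ is still defined and satisfies~\eqref{eq:decay}.

Extend $z\circ j$ from this collar to a smooth function $\zeta$ on $U\cap\M_1$ that takes values in the coordinate disc and is constant near the punctures outside $P$. If $a$ exists, we also require that $\zeta$ has no zeros and equals $\xi|\xi|^N$ near $a$, where $\xi$ is a local coordinate. For large $N$, the differential of $\zeta$ is bounded by a constant depending on $\tau$.

Define $\iota$ on $U$ by $z\circ\iota=\chi^{\nu(b)}\zeta$, where $\chi$ decreases linearly from $1$ to $\epsilon$ across the collar and equals $\epsilon$ beyond it. On the collar, $\|D\iota\|=O(e^{-c\tau})$. Beyond it, $\|D\iota\|$ is as small as we wish once $\epsilon=\epsilon(\tau)$ is small. The map extends over the punctures outside $P$. It is homotopic to $J$ relative to $\partial U$, since both are maps of a disc into a disc, or of a once-punctured disc into a once-punctured disc.

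Now let $\gamma\in\Cc$. We have to map $B_\gamma\setminus W$ onto a subcylinder of $A_\gamma$ whose ends are at depth $t\ge\tau/\D$. By~\eqref{eq:r}, the total normalized length of the non-trivial cylinders in $B_\gamma\setminus W$ is
\[
\tau^2(T_2r)_\gamma-O(\tau)\ge\tau^2r_\gamma-O(\tau).
\]
Let the longitudinal coordinate of $\iota$ be affine on these cylinders, with a common slope, and constant on the annuli between them. The slope is at most $1+O(1/\tau)$.

On each non-trivial cylinder, let the angular coordinate of $\iota$ be the normalized angle, with consistent orientations. Extend it smoothly over the annuli in between, independently of $\tau$. We take the extension to be constant near the punctures and on the discs with trivial boundaries.

Finally, shear one of the cylinders linearly by a total angle $c_\gamma$. Choose $c_\gamma$ so that $\iota$ matches $j$ at both ends and is homotopic to $J$ relative to the boundary. This is possible because such homotopy classes differ only by full twists. Changing $\tau$ changes the construction by a homotopy, so $c_\gamma$ does not depend on $\tau$. The shear thus has slope $O(\tau^{-2})$, and (3) follows.

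For $\gamma=\gamma_a$, the last cylinder of $B_\gamma$ and the target are half-infinite. We use the same construction with slope $1$. No shear is needed, as $B_\gamma$ retracts onto its boundary circle.
\end{proof}

On a common boundary of two smooth pieces we use the differential from the piece contained in $W$ or in $Y'$, if there is one. The chain rule then holds almost everywhere along every Lipschitz path. Put
\[
\mathcal K_pu(x)=\sum_{f(y)=x}u(\iota(y))\|D\iota(y)\|^p.
\]

\begin{proposition}
\label{pr:contraction}
For every $p>2$ there is $\kappa_p<1$ with the following property. If $\kappa>\max(\kappa_p,\lambda_p(\Cc))$, then for all large $\tau$ there is a Borel function $u$ on $\M$, bounded above and below by positive constants, such that $\mathcal K_pu\le\kappa u$.
\end{proposition}

\begin{proof}
Take $h$ and $\kappa_0$ from Lemma~\ref{lem:weight}. Let $\kappa_p$ be the larger of $\kappa_0$ and the spectral radius of the $P_\infty$-block of $T_p^+$. There are $\kappa_1<\kappa$ and a positive row vector $\omega$ such that $\omega T_p^+<\kappa_1\omega$ in every coordinate. Let $u_1=h$ on $Y_\tau$ and $u_1=0$ elsewhere. Let $u_2=1$ on $Y$ and $u_2=\omega_\gamma$ in the interior of $A_\gamma$.

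Note that $\|D\iota\|=O(1)$ everywhere. On $W$ this holds because $R$ does not contract $\sigma$, $\rho\asymp t\sigma$, and $t\circ R\ge t$.

We first estimate $\mathcal K_pu_1$. The points $y\in W$ contribute $\mathcal L_ph(x)\le\kappa_0h(x)$ if $x\in Y_\tau$, and nothing otherwise. The complementary discs contribute $o(1)$, since $h$ is bounded. On $B_\gamma\setminus W$ we have $u_1\circ\iota=O(\tau^{1-p/2})$. Thus
\begin{equation}
\label{eq:u1}
\mathcal K_pu_1\le\kappa_0u_1+o(1)u_2.
\end{equation}

Next fix a constant $\tau_1>\D t_0$, and let $x\in A_{\gamma'}\setminus Y_{\tau_1}$. Consider a component $\delta$ of $f^{-1}(\gamma')$ isotopic to $\gamma\in\Cc^+$. The point $x$ has $d_\delta$ preimages in $A_\delta$. Whether or not they lie in $W$, they are mapped by $\iota$ into the interior of $A_\gamma$, with $\|D\iota\|\le(1+o(1))/d_\delta$. The preimages in trivial cylinders contribute at most $Ce^{-c\tau_1}+o(1)$, by~\eqref{eq:decay} and Lemma~\ref{lem:iota}. Hence
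\[
\mathcal K_pu_2(x)\le(1+o(1))(\omega T_p^+)_{\gamma'}+Ce^{-c\tau_1}+o(1)\le\kappa_1u_2(x),
\]
provided that first $\tau_1$ and then $\tau$ are taken large. On $Y_{\tau_1}$ we have $\mathcal K_pu_2=O(1)$, while $u_1$ is bounded below. So, for a constant $C_1$ independent of $\tau$,
\begin{equation}
\label{eq:u2}
\mathcal K_pu_2\le\kappa_1u_2+C_1u_1.
\end{equation}

Choose $\epsilon>0$ with $\kappa_0+C_1\epsilon<\kappa$, and put $u=u_1+\epsilon u_2$. By~\eqref{eq:u1} and~\eqref{eq:u2},
\[
\mathcal K_pu\le(\kappa_0+C_1\epsilon)u_1+(\kappa_1\epsilon+o(1))u_2\le\kappa u
\]
for all large $\tau$.
\end{proof}

\subsection{The upper bound}

\begin{proposition}
\label{pr:upper}
The group $G$ is contracting, and $\theta_p^p\le\max(\kappa_p,\lambda_p(\Cc))$ for all $p>2$.
\end{proposition}

\begin{proof}
Fix $p>2$ and $\kappa>\max(\kappa_p,\lambda_p(\Cc))$. Also fix $p_1>Q(f)$ and $\bar\kappa$ with $\max(\kappa_{p_1},\lambda_{p_1}(\Cc))<\bar\kappa<1$. The map $\iota$ does not depend on the exponent. So we can fix $\tau$ such that Proposition~\ref{pr:contraction} applies to both $(p,\kappa)$ and $(p_1,\bar\kappa)$. From now on constants may depend on $\tau$, and lengths are measured in $\rho$.

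A \emph{pullback} of a Lipschitz path $\beta\colon[0,1]\arr\M$ is the $\iota$-image of one of its $\D$ lifts by $f$. Put $E(\beta)=\int_0^1u(\beta(s))|\beta'(s)|_\rho^p\,ds$. Since $\mathcal K_pu\le\kappa u$, the energies of the pullbacks of $\beta$ add up to at most $\kappa E(\beta)$. By induction and Jensen's inequality,
\begin{equation}
\label{eq:energy}
\sum_{\tilde\beta}\operatorname{length}(\tilde\beta)^p\le C_\beta\kappa^n,
\end{equation}
where the sum is over the $\D^n$ $n$-fold pullbacks of $\beta$. The same estimate with $p_1$ shows that each $n$-fold pullback has length at most $C_\beta\bar\kappa^{n/p_1}$.

Choose the paths $\ell_x$, and loops representing the elements $g\in G$, to be Lipschitz. Iterating~\eqref{eq:section}, we get for $v\in\alb^n$
\[
g|_v=[\ell_{g(v)}^{-1}\,g_v\,\ell_v].
\]
Here $g_v$ runs through the $n$-fold pullbacks of $g$. The path $\ell_{vx}$ is $\ell_x$ followed by a pullback of $\ell_v$. So $\ell_v$ is a concatenation of $k$-fold pullbacks of the paths $\ell_x$, one for each $k<n$. Hence all $\ell_v$ have length at most some constant $L$.

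Let $N\subset G$ be the set of elements represented by loops of length at most $2L+1$. We claim that $N$ is finite. The ends of $\M$ at $P_\infty$ are complete. A small loop around a point of $P\setminus P_\infty$ has finite order in $G$, because the local degrees of the iterates of $f$ over this point are bounded. So the completion of the covering of $\M$ with deck group $G$ is a locally compact length space. Its closed balls are compact, and the orbit of the basepoint is closed and discrete. This proves the claim.

The lengths of the paths $g_v$ tend to $0$ as $|v|\to\infty$. So $g|_v\in N$ for all long words $v$, and $G$ is contracting.

Choose $k$ so that all level $k$ sections of elements of $N$ lie in $\nuke$. For $v\in\alb^n$ and $w\in\alb^k$, put
\[
\phi(vw)=\sum_{s\in\nuke}\operatorname{length}(s_v).
\]
If a path in $\G_{n+k}$ is essential, then the label of its prefix path in $\G_n$ is not in $N$. This label is represented by a loop made of the paths $s_v$ corresponding to the edges, together with two connecting paths of length at most $L$. So the paths $s_v$ have total length greater than $1$, and $\phi$ is admissible. By~\eqref{eq:energy}, $M_p(n+k)\le C\kappa^n$. Hence $\theta_p^p\le\kappa$.
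\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
By Lemma~\ref{lem:lower}, Theorem~\ref{th:known} and Proposition~\ref{pr:upper}, for $p>2$ we have
\[
\lambda_p(f)\le\eta_p^p\le\theta_p^p\le\max(\kappa_p,\lambda_p(f)),\qquad\kappa_p<1.
\]
For $2<p\le Q(f)$ we have $\lambda_p(f)\ge1$, so all four numbers are equal. Letting $p$ decrease to $2$ and using continuity, we get $\theta_2^2\le\max(1,\lambda_2(f))=\lambda_2(f)$. So equality holds for $p=2$ as well.

For $p>Q(f)$ we get $\eta_p\le\theta_p<1$. For $1<p<Q(f)$, Lemma~\ref{lem:lower} gives $\theta_p\ge\eta_p>1$. Therefore $\cdim(G)=\ldim(G)=Q(f)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bonk}]
An expanding Thurston map has no Levy cycles~\cite{BD}. If it has no periodic critical points, then it is topologically conjugate to the limit dynamical system of its iterated monodromy group~\cite[Section~5.5]{N3}. The conjugacy is quasisymmetric with respect to the visual metrics, by~\cite[Theorem~2.8.2]{HP2} and~\cite[Section~6]{HP3}. Now apply Theorem~\ref{th:B}.
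\end{proof}

\begin{example}
Proposition~\ref{pr:upper} holds for any choice of the maximal multicurve $\Cc$, so $Q(f)$ can be read off from this one multicurve. Suppose that $|P|=4$. Then an obstruction is a single curve $\gamma$, and it is automatically maximal. Let $d_1,\ldots,d_k$ be the degrees of the preimages of $\gamma$ that are isotopic to $\gamma$. The conformal dimension is the unique solution $Q$ of
\[
d_1^{1-Q}+\cdots+d_k^{1-Q}=1,
\]
regardless of how $f$ behaves elsewhere. For the map of the pillowcase induced by $(x,y)\mapsto(2x,3y)$ this gives $Q=1+\log3/\log2$, the known value for this Latt\`es-type example.
\end{example}

\end{document}
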